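\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bC}{\mathbf{C}}\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\bF}{\mathbf{F}}\newcommand{\bV}{\mathbf{V}}
\newcommand{\bI}{\mathbf{I}}\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Sp}{\mathsf{Sp}}\newcommand{\SL}{\mathsf{SL}}\newcommand{\GL}{\mathsf{GL}}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

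\title{Linear quotients admitting a symplectic resolution in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, over every algebraically closed field, the finite groups $G<\Sp(V)$ for which $V/G$ has a projective symplectic resolution. The characteristic may divide $|G|$ and may equal two. In particular, the Bellamy--Schedler quotient by $Q_8\times_{\bZ/2}D_8$ has such a resolution in every characteristic other than two, and the only other exceptional example in any characteristic is the quotient by $G_4$. We also show that every projective symplectic resolution of a linear quotient in positive characteristic lifts to the Witt vectors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
Let $k$ be an algebraically closed field of characteristic $p\ge0$. By a \emph{pair} $(V,G)$ we mean a symplectic vector space $(V,\omega)$ over $k$ with a finite subgroup $G<\Sp(V)$. Consider the following pairs:
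\begin{enumerate}
\item[(i)] $K\wr S_n=K^n\rtimes S_n$ acting on $(k^2)^n$, where $n\ge1$ and $K<\SL_2(k)$ is a finite group, possibly trivial, with $p\nmid|K|$;
\item[(ii)] $S_{n+1}$ acting on $\h\oplus\h^*$, where $\h$ is the reflection representation and $p\nmid n+1$;
\item[(iii)] the reflection group $G_4<\GL(\h)=\GL_2(k)$ acting on $\h\oplus\h^*$, where $p\ne2,3$;
\item[(iv)] $Q_8\times_{\bZ/2}D_8$ acting on $k^2\otimes k^2$, where $p\neq2$.
\end{enumerate}
Over $\bC$, each quotient $V/G$ in this list has a symplectic resolution. Case (iv) is the main theorem of Bellamy and Schedler \cite{BS13}. We prove that these resolutions exist over $k$, and that the list is complete over every $k$.

\subsection{Symplectic resolutions}
The form $\omega$ descends to a rational two-form on $X=V/G$. A \emph{symplectic resolution} is a projective birational morphism $\pi:Y\to X$, with $Y$ smooth, such that this form is regular and nondegenerate on $Y$. Call $(V,G)$ \emph{resolvable} if one exists. Call it \emph{standard} if it is isomorphic to a product of pairs of types (i)--(iv).

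\begin{theorem}\label{t:main}
Over any algebraically closed field, a pair $(V,G)$ is resolvable if and only if it is standard.
\end{theorem}

\begin{corollary}\label{c:lift}
If $p>0$, every symplectic resolution of $V/G$ lifts, together with $(V,G)$, to the ring $W$ of Witt vectors of $k$.
\end{corollary}

\begin{remark}
We do not treat nonprojective resolutions or nonreduced group schemes. Also, ``symplectic'' cannot be weakened to ``crepant'' when $p>0$. For odd $p$, let $\bZ/p$ act symplectically with $p$ Jordan blocks of size two. This pair is not standard, but its quotient has a crepant resolution \cite{FL}.
\end{remark}

\subsection{Reduction to characteristic zero}
A \emph{parabolic} subgroup of $G$ is the stabilizer of a vector. The theorem follows from four propositions.

\begin{proposition}\label{p:exist}
Standard pairs are resolvable.
\end{proposition}

\begin{proposition}\label{p:wild}
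Let $p>0$. Suppose that $(V,G)$ is resolvable, that its proper parabolic subgroups are standard, and that $V^G$ is nonzero and isotropic. Then $(V,G)$ is standard.
\end{proposition}

\begin{proposition}\label{p:lift}
Let $p>0$ and let $Y\to V/G$ be a symplectic resolution. Suppose either that $(V,G)$ is standard, or that $V^G=0$ and all proper parabolic subgroups are standard. Then $(V,G)$ and $Y$ lift to $W$, and $(V,G)$ is standard.
\end{proposition}

\begin{proposition}\label{p:zero}
If $p=0$, resolvable pairs are standard.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:lift}]
By Propositions \ref{p:exist} and \ref{p:zero}, we need only show that a resolvable pair is standard when $p>0$. In \S\ref{s:general} we show that resolvability passes to parabolic subgroups and survives the removal of a trivial symplectic summand. By induction on $|G|$, we may thus assume that the proper parabolic subgroups are standard and that $V^G$ is isotropic. Now Proposition \ref{p:wild} or \ref{p:lift} applies. The corollary then follows from Proposition \ref{p:lift}.
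\end{proof}

\subsection{Restrictions on the $p$-subgroups of $G$}
In characteristic zero, $\omega$ is regular on every resolution of $V/G$, and only nondegeneracy is at issue. When $p$ divides $|G|$, regularity is already a strong condition. We use it in the following form, which can be tested on subgroups.

\begin{proposition}\label{p:test}
Let $(V,G)$ be resolvable. Let a subgroup $S<G$ act faithfully on a normal affine variety $C$ with smooth quotient $B$, and let $\xi,\eta:C\to V$ be equivariant morphisms. Then the invariant forms $\omega(\xi,d\eta)$ and $\eta^*\omega$ are regular on $B$.
\end{proposition}
\begin{proof}
By Galois descent, there are equivariant morphisms $\xi_1=\xi,\ \xi_2=\eta,\ \xi_3,\dots,\xi_r$ spanning $V$ over $k(C)$. The map $\Phi=\sum z_i\xi_i:C\times\bA^r\to V$ is dominant and descends to $B\times\bA^r\to X$. Since $\pi$ is proper, the latter map lifts to $Y$ outside codimension two. Hence $\Phi^*\omega$ is regular on $B\times\bA^r$. Its restriction to $z_2=1$, $z_3=\dots=z_r=0$ is $\eta^*\omega+dz_1\wedge\omega(\xi,d\eta)$ modulo $z_1$.
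\end{proof}

We will apply this mainly to Artin--Schreier curves, where the form has an explicit simple pole unless $S$ acts in a very special way.

\subsection{Earlier work}
Over $\bC$, the classification was reduced to $42$ groups in $\Sp_4(\bC)$ by \cite{Ver,GK,Gor,Bel09,BS16,Yam,BST22,BST23}; see \cite[Remark 4.1]{Thi} for the count. We rely on this work, which is summarized in the appendix. Our lifting argument needs the remaining groups as well, so we exclude them in \S\ref{s:zero}. That section uses the partial resolutions of \cite{BS16} and the fake degree argument of \cite{Gor,Bel09}. Explicit complex resolutions in cases (iii) and (iv) were found, with computer assistance, by Lehn and Sorger \cite{LS} and by Donten-Bury and Wi\'sniewski \cite{DW}.

In positive characteristic, reduction from $\bC$ gives resolutions for unspecified large $p$, as in \cite{BK}. The Hilbert scheme examples are well known; see the survey \cite{Yas21}. Crepant resolutions for groups of order $p$ are studied in \cite{Yas14,FL}. We know of no earlier classification in the modular case. Lemmas \ref{l:extend} and \ref{l:generate} adapt arguments of Kaledin \cite{Kal03} and Verbitsky \cite{Ver}, and the weight estimate in Lemma \ref{l:weights} is of the kind used by Teleman \cite{Tel}.

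\section{Parabolic subgroups and the scaling action}\label{s:general}
\subsection{Notation}
For $H<G$, let $[V,H]=\sum_{h\in H}(h-1)V=(V^H)^\perp$. Its dimension is the \emph{rank} of $H$, and we use the same terms for elements. A \emph{reflection} is an element $s$ of rank two, and $[V,s]$ is its \emph{plane}. For a subspace $A$, the group $G_A=\{g:[V,g]\subseteq A\}$ is parabolic, being the stabilizer of a general vector of $A^\perp$. We write $\Tr_H=\sum_{h\in H}h$. This operator is self-adjoint.

\subsection{Equivariance of resolutions}
\begin{lemma}\label{l:extend}
Let $\Omega\subseteq X$ be an open set meeting the image of $V^G$. Every symplectic resolution of $\Omega$ extends to one of $X$ of the form
\[
Y=\Proj\bigoplus_{j\ge0}I_j,\qquad I_j=H^0(Y,\cO(-jE))\subseteq k[X],
\]
with $E$ exceptional. The group $B=V^G\rtimes\Gm$ acts on $Y$.
\end{lemma}
\begin{proof}
As $X$ is $\mathbf Q$-factorial, the given resolution has a relatively ample divisor $-E$ with $E$ exceptional. The valuations of its exceptional divisors form a finite set $\Sigma$. By smoothness, $\Sigma$ is the set of all exceptional divisorial valuations of discrepancy zero whose center meets $\Omega$.

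For $\nu\in\Sigma$ we therefore have $b\nu\in\Sigma$ for $b$ in a dense open subset of $B$. Finitely many translates of that subset cover $B$, so the orbit of $\nu$ is finite. Since $B(k)$ is generated by divisible groups, it fixes $\nu$. Thus the ideals $I_j\subseteq k[X]$ defined by these valuations are $B$-stable. The translates of $\Omega$ cover $X$, and $B$ only rescales $\omega$, so $\Proj\bigoplus I_j$ is a symplectic resolution.
\end{proof}

If $P$ is the stabilizer of $v$, then $V/P\to V/G$ is \'etale at $v$. So $Y$ induces a symplectic resolution of $V/P$. Also, if $V_0\subseteq V^G$ is a symplectic subspace, the translation action gives $Y=V_0\times Y_1$, where $Y_1$ is a symplectic resolution of $V_0^\perp/G$.

\begin{lemma}\label{l:weights}
Let $F=\pi^{-1}(0)$. Then $\dim F\le\frac12\dim V$, and the local cohomology groups $H^*_F(Y,\cO)$ and $H^*_F(Y,T_Y)$ have no $\Gm$-invariants.
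\end{lemma}
\begin{proof}
Along a component $C$ of $Y^{\Gm}$, write $T_Y=N_-\oplus T_C\oplus N_+$ according to the sign of the weights. The form $\omega$ pairs weight $a$ with weight $2-a$, so at most half the weights are nonpositive. By the Bia{\l}ynicki-Birula decomposition \cite{Hes}, $F$ is filtered by affine bundles over the $C$ with fibers $N_-$. This gives the bound.

The local cohomology of a vector bundle $\mathcal E$ along such a stratum is built from the cohomology on $C$ of the bundles
\[
\mathcal E\otimes\Sym^i(N_-^*)\otimes(\Sym^jN_+^*)^*\otimes\det N_+.
\]
Their weights are positive for $\mathcal E=\cO$. They are also positive for $\mathcal E=T_Y$, since a nonpositive weight of $T_Y$ is $2-a$ with $a$ a weight of $N_+$.
\end{proof}

\begin{lemma}\label{l:generate}
Suppose that $U=V^G$ is isotropic and $\dim U^\perp/U\ge4$. Then no divisor of $Y$ lies over $U$, and $G$ is generated by its proper parabolic subgroups.
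\end{lemma}
\begin{proof}
The preimage of $U$ has dimension $\dim U+\dim F$, hence codimension at least two. Let $N$ be the normal subgroup generated by the proper parabolic subgroups. Then $V/N\to X$ is \'etale away from $U$. By purity, the normalization $Y'$ of $Y$ in $k(V)^N$ is \'etale over $Y$.

Thus $G/N$ acts freely on $Y'$, and on the component $C$ of $(Y')^{\Gm}$ that attracts a dense open set. The quotient of $C$ is smooth, projective and separably dominated by $V$. It is therefore simply connected by a theorem of Koll\'ar \cite[Corollaire 3.6]{Deb}. Hence $G=N$.
\end{proof}

\section{Proof of Proposition \ref{p:exist}}
\subsection{The infinite families}
Let $\Sigma$ be the minimal resolution of $k^2/K$, a symplectic surface. Then $\Hilb^n\Sigma$ is a projective resolution in case (i). We need only check the form at a general point of the boundary divisor, so we may take $n=2$.

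Write the form on $\Sigma$ as $f\,dx\wedge dy$ in \'etale coordinates. Coordinates on $\Hilb^2\Sigma$ are $e_1=x_1+x_2$, $e_2=x_1x_2$, $a$ and $b$, where $y_i=a+bx_i$. Since $dx_i=(x_i\,de_1-de_2)/(2x_i-e_1)$, the coefficients of $\sum_if(x_i,y_i)\,dx_i\wedge dy_i$ are divided differences, hence regular. The form is nondegenerate because $dx_1\,dx_2\,dy_1\,dy_2=\pm de_1\,de_2\,da\,db$. Case (ii) follows by splitting off a trivial summand.

\subsection{The group $Q_8\times_{\bZ/2}D_8$}
As in \cite{BS13}, realize $G$ in $Q_8\wr S_2$ as the group generated by the elements $(\pm g,g)$ and the swap $\sigma$. The quotient of $V$ by $\{\pm1\}^2$ is resolved by $T^*(\bP^1\times\bP^1)$. The remaining group is $\Gamma\times\langle\sigma\rangle$, where $\Gamma=Q_8/\{\pm1\}$ acts diagonally. For $b\in\Gamma$, the involution $b\sigma$ fixes the graph of $b$.

Suppose that $1\ne a\in\Gamma$ fixes $(x,y)\in\bP^1\times\bP^1$. As $\Gamma$ permutes the two fixed points of $a$ transitively, $y=bx$ for some $b$. The stabilizer of $(x,y)$ is then generated by $b\sigma$ and $ab\sigma$. So the quotient of $T^*(\bP^1\times\bP^1)$ has only singularities of types $A_1\times\bA^2$ and $A_1\times A_1$. They lie along four surfaces indexed by $b$, and in the second type the two branches belong to different surfaces. Blowing up these surfaces in turn gives a symplectic resolution.

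\subsection{The group $G_4$}
Let $p\ne2,3$ and $X=T^*\h/G_4$. The plane $\h/G_4$ has coordinates of degrees $4$ and $6$, and its discriminant $D$ is a cuspidal cubic. Identify it with $\{x\in k^3:\sum x_i=0\}/S_3$, matching the discriminants. Then $T^*(\bA^2\setminus D)$ is open both in $X$ and in the Hilbert scheme $\mathsf H$ of triples $(x_i,y_i)\in\bA^2$ with sum zero. We will build a resolution of $X$ from charts of $\mathsf H$.

At a general point of $D$, take coordinates $z,z'$ with $D=\{z=0\}$, and momenta $\zeta,\zeta'$. Let $v_i$ be the monomial valuation with values $i,0,1-i,0$ on $z,z',\zeta,\zeta'$. Let $Y^\circ$ be the minimal resolution of $X\setminus0$, whose singularities are of type $A_2$. By the toric description of type $A$ singularities, the prime divisors of $Y^\circ$ outside $T^*(\bA^2\setminus D)$ are $v_1,v_2,v_3$, the first two being exceptional. Those of $\mathsf H$ are $v_1,v_2$.

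The variety $\mathsf H$ is covered by three copies of $\bA^4$, the nonvanishing loci of the sections
\[
\delta_0=\det(1,y,y^2),\qquad\delta_1=\det(1,x,x^2),\qquad\delta_2=\det(1,x,y)
\]
of $\cO(1)$. Call the last two $U_1$ and $U_2$. The first is $T^*\bA^2$, with base coordinates $\xi_2=\sum y_i^2$, $\xi_3=\sum y_i^3$ and momenta $\eta_2,\eta_3$ determined by
\begin{equation}\label{e:momenta}
x_i=2\eta_2y_i+3\eta_3(y_i^2-\xi_2/3).
\end{equation}
Embed it in $T^*\bP^2$, putting $\xi_0=1$ and $\eta_0=-\xi_2\eta_2-\xi_3\eta_3$. Let $U_0=\Spec k[T^*\bP^2]$, the cone of traceless matrices $(\xi_i\eta_j)$ of rank at most one.

The divisor at infinity in $T^*\bP^2$ is $v_3$. Indeed, put $x_-=x_1-x_2$ and $y_-=y_1-y_2$. Then $y_-^{-2},\,y_3,\,x_-y_-^3,\,x_3$ are \'etale coordinates at a general point of this divisor, and the first defines it. So $x_-^2$ has order $3$, and its momentum, a multiple of $y_-/x_-$, has order $-2$.

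Put $f_i=\delta_1\delta_i$. The orders of $f_0,f_1,f_2$ along $(v_1,v_2,v_3)$ are $(1,1,0)$, $(1,2,3)$ and $(1,1,1)$. So they lie in the ideal $I\subset k[X]$ of the singular locus. Every prime divisor of $T^*\bP^2$, $U_1$ or $U_2$ occurs on $Y^\circ$. On these three varieties, $f_0,f_1,f_2$ respectively vanish only along exceptional divisors, to order one. Hence
\[
k[X][I/f_i]\subseteq k[U_i]\qquad(i=0,1,2).
\]

Let $\iota$ be an automorphism of $X$ that interchanges $\h$ and $\h^*$, induced by the outer automorphism of $G_4$. The invariants of bidegree $(3,3)$ on $\h\oplus\h^*$ form a plane, since $\Sym^3\h$ is a sum of two distinct irreducibles. This plane contains $f_0$ and the cube of the canonical pairing, which is not in $I$. So $\iota$ rescales $f_0$. Now $k[U_0]$ is the ring of functions on $Y^\circ$ minus the nonexceptional zeros of $f_0$, so $\iota$ acts on $U_0$. It preserves the degree in $x$ and reverses the weight $\deg_x-\deg_y$. It therefore sends $\xi_i\eta_j$ to a multiple of $\xi_j\eta_i$ for $i\ne j$.

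Blow up $X$ along $(f_0,f_1,f_2,\iota f_1,\iota f_2)$. We claim that $U_i$ is finite over the chart $f_i\ne0$. A suitable rescaling of $x$ and $y$ contracts $U_i$ to its origin. So it suffices to show that the invariants of positive degree and the four other ratios $f/f_i$ vanish simultaneously only there.

On $U_0$, any larger torus-stable closed set contains an elementary matrix $E_{ij}$ with $i\ne j$. Using $\iota$, we need only test three of them. By \eqref{e:momenta}, $f_2/f_0=-3\xi_0\eta_3$ is nonzero at $E_{03}$, and $f_1/f_0$ equals $8$ at $E_{02}$. The invariant $\sum x_i^2=4\xi_2\eta_2^2+12\xi_3\eta_2\eta_3+\frac32\xi_2^2\eta_3^2$ equals $\frac32$ at $E_{23}$.

On $U_1$, the base coordinates are invariants. Write $y=ax+bx^2+\mathrm{const}$, so that $a,b$ are the fiber coordinates. Then $f_2/f_1=b$, and $f_0/f_1\equiv a^3$ modulo $b$.

On $U_2$ we have coordinates $u_0,\dots,u_3$, with
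\[
x^2=u_1x+u_0y+2(u_1^2-u_0u_2),\qquad y^2=u_3x+u_2y+2(u_2^2-u_1u_3).
\]
The functions $f_1/f_2=u_0$, $f_0/f_2=-u_3$ and $\sum x_i^2=6(u_1^2-u_0u_2)$ cut out the $u_2$-axis, where $\xi_2=6u_2^2$ and $\xi_3=6u_2^3$. By \eqref{e:momenta}, $\eta_2/\eta_3=-\frac32u_2$. Finally, $\iota f_2/f_2$ is a nonzero multiple of $\xi_3\eta_0/\eta_3=\xi_3(\frac32u_2\xi_2-\xi_3)$, which equals $18u_2^6$ on the axis. This proves the claim.

The normalized blow-up is thus covered by $U_0$ and four symplectic affine spaces. Blowing up the closure of the Weil divisor $\xi_0=0$ of $U_0$ replaces $U_0$ by a cotangent bundle of $\bP^2$ and changes nothing else. This is the required resolution.\qed

\section{Proof of Proposition \ref{p:wild}}
Throughout this section, $p>0$ and $(V,G)$ is resolvable.

\subsection{Consequences of Proposition \ref{p:test}}
Each curve below is the normalization of the affine $t$-line in the indicated extension of $k(t)$. Pole orders at $t=0$ are normalized so that $t^{-1}$ has order one.

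\begin{lemma}\label{l:AS}
Let $S<G$, $w\in V$ and $w_0\in V^S$. Suppose that $gw=w+\chi(g)w_0$ for all $g\in S$, where $\chi:S\to k$ is an injective homomorphism. Then $w_0\in\Tr_SV$.
\end{lemma}
\begin{proof}
Let $q=|S|>1$ and $A(u)=\prod_g(u-\chi(g))$. This polynomial is additive, with derivative a constant $a\ne0$. Let $S$ act on the curve $A(u)=t^{1-q}$ by $u\mapsto u+\chi(g)$. Then $u$ has pole order less than one, $du=a^{-1}t^{-q}dt$, and $\phi=w+uw_0$ is equivariant.

Let $\Tr_Sw'=0$, and let $\psi(u)$ be the polynomial of degree less than $q$ with $\psi(\chi(g))=gw'$. It is equivariant. Its coefficient of $u^{q-1}$ is $a^{-1}\Tr_Sw'=0$. So $\xi=t^{q-2}\psi$ and $\eta=t\phi$ are regular. The polynomials $\omega(\psi,\phi)$ and $\omega(\psi,w_0)$ are invariant of degree less than $q$, hence constant. Therefore
\[
\omega(\xi,d\eta)=\omega(w',w)\,t^{q-2}dt+a^{-1}\omega(w',w_0)\,dt/t.
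\]
By Proposition \ref{p:test}, $w_0\in(\ker\Tr_S)^\perp=\Tr_SV$.
\end{proof}

\begin{corollary}\label{c:odd}
Let $p$ be odd and let $g\in G$ have order $p$. Its Jordan blocks have size $1$ or $p$, and the number $b$ of the latter is even. Thus $[V,g]$ has dimension $b(p-1)$, and its radical $(g-1)^{p-1}V$ has dimension $b$.
\end{corollary}
\begin{proof}
By the lemma, $V^g\cap[V,g]$ lies in the image of $\Tr_{\langle g\rangle}=(g-1)^{p-1}$. This gives the block sizes. For any $S$, the form $\omega(\Tr_Sv,v')$ is skew-symmetric, so $\Tr_S$ has even rank.
\end{proof}

\begin{lemma}\label{l:two}
Let $p=2$.
\begin{enumerate}
\item[(a)] For every involution $g\in G$ and every $v\in V$, we have $\omega(v,gv)=0$.
\item[(b)] If $S<G$ is cyclic of order four, then $\Tr_S\ne0$.
\item[(c)] If $S\cong(\bZ/2)^2$ and $\Tr_S=0$, then $V$ is a sum of $S$-modules $k$ and $k[S/H]$ with $|H|=2$.
\item[(d)] If $|S|=4$ and $\Tr_S\ne0$, then $\omega$ has rank at least four on $[V,S]$.
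\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $g$ swap the coordinates of $\bA^2$, and put $\eta=x_1v+x_2gv$. Then $\eta^*\omega=\omega(v,gv)\,dx_1\wedge dx_2$, and $dx_1\wedge dx_2$ has a pole on the quotient.

(b) Let $g$ generate $S$ and put $N=g-1$, so that $\Tr_S=N^3$. Suppose $N^3=0$. As $N^2\ne0$, we can choose $w,w'$ with $\omega(w',N^2w)=1$. Let $g$ act on the curve
\[
u^2+u=f,\qquad z^2+z=uf,\qquad f=t^{-1},
\]
by $(u,z)\mapsto(u+1,z+u)$. The pole orders of $u$ and $z$ are $\frac12$ and $\frac34$. Put $\gamma=1+uN+zN^2$. Then $\xi=t\gamma w'$ and $\eta=t\gamma w$ are regular and equivariant. We have $du=df$ and $dz=(u+f)df$. Also $\omega(N^iw',N^jw)$ is $1$ for $i+j=2$ and $0$ for $i+j>2$. Hence $\omega(\gamma w',\gamma w)$ has pole order at most one, and $\omega(\gamma w',d(\gamma w))=(f+\mathrm{const})\,df$. So $\omega(\xi,d\eta)$ has polar part $dt/t$, a contradiction.

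(c) Let $g_1,g_2$ generate $S$ and put $N_i=g_i-1$. All products $N_iN_j$ vanish, so $V$ decomposes according to Kronecker's normal form of the pencil $(N_1,N_2)$. By Lemma \ref{l:AS}, there is no $w$ with $N_2w=\alpha N_1w\ne0$ and $\alpha\notin\bF_2$. This excludes the regular blocks with eigenvalue outside $\bP^1(\bF_2)$. It also excludes the singular blocks $k^{m+1}\rightrightarrows k^m$ with $m\ge1$, and hence their duals, as $V\cong V^*$.

It remains to exclude a regular block of size at least two with eigenvalue in $\bP^1(\bF_2)$. After changing generators, such a block gives $w_1,w_2$ with $N_2w_1=0$ and $N_2w_2=N_1w_1\neq0$. Take the curve
\[
u_1^2+u_1=t^{-3},\qquad u_2^2+u_2=t^{-5},
\]
where $g_i$ adds $1$ to $u_i$. The pole orders of $u_1$ and $u_2$ are $\frac32$ and $\frac52$. That of $u_1+tu_2$ is $\frac34$, since its square is $u_1+t^2u_2$. The operator $\gamma=1+u_1N_1+u_2N_2$ preserves $\omega$. For any $w'$, the maps $\xi=t^3\gamma w'$ and $\eta=t\gamma(w_1+tw_2)$ are regular and equivariant. As $du_1=t^{-4}dt$ and $du_2=t^{-6}dt$, the polar part of $\omega(\xi,d\eta)$ is $\omega(w',N_1w_1)\,dt/t$. This is nonzero for some $w'$, a contradiction.

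(d) The form $\omega(\Tr_Sv,v')$ is alternating: for $v=v'$, the terms of mutually inverse elements cancel, and those of involutions vanish by (a). Choose $v,v'$ on which it is nonzero. They generate a free module $M$ of rank two. It is nondegenerate, since its socle pairs nondegenerately with $\langle v,v'\rangle$. Now $[M,S]$ has dimension six, and its radical $M^S$ has dimension two.
\end{proof}

\begin{lemma}\label{l:indep}
Let $g_1,\dots,g_r\in G$ be distinct elements of order $p$ and rank $2(p-1)$. If the spaces $[V,g_i]$ are pairwise orthogonal, then their sum is direct.
\end{lemma}
\begin{proof}
We have $(g_i-1)(g_j-1)=0$ for $i\ne j$. By induction, every proper subfamily is independent. For the product $g$ of such a subfamily, $[V,g]$ is then the sum of the corresponding $[V,g_i]$.

Let $p$ be odd, and put $g=g_1\cdots g_{r-1}$ and $h=g_r$. They generate $S\cong(\bZ/p)^2$, since $[V,g]$ is not isotropic, and $\Tr_S=0$. A vector $w_0\in[V,g]\cap[V,h]$ is fixed by $S$. By Corollary \ref{c:odd}, $w_0=(g-1)w_1=(h-1)w_2$ with $w_1\in[V,g]$ and $w_2\in[V,h]$. Lemma \ref{l:AS}, applied to $w_1+\alpha w_2$ with $\alpha\notin\bF_p$, gives $w_0=0$.

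Let $p=2$. In a module as in Lemma \ref{l:two}(c), the three spaces $[V,g]$, $1\neq g\in S$, have zero intersection, and their dimensions add up to $2\dim[V,S]$. Suppose $r=2$ and both planes contain $e\ne0$. By Lemma \ref{l:two}(a), $g_i-1=e\wedge e_i$ for some $e_i$, so $e\in[V,g_1g_2]$, a contradiction. If $r\ge3$, let $S$ be generated by $g_1\cdots g_{r-1}$ and $g_2\cdots g_r$. Its involutions have ranks $2r-2$, $2r-2$ and $4$, so $\dim[V,S]=2r$.
\end{proof}

\subsection{Recollections on reflections}\label{ss:refl}
A reflection of order two has the form $s=1-\phi\phi^*$. Here $\phi:k^2\to V$ is injective, $\phi^*$ is its symplectic adjoint, and $\phi^*\phi=2$. For $p=2$ this uses Lemma \ref{l:two}(a). We may change $\phi$ by $\SL_2(k)$.

Let $s_1,s_2$ have independent planes, and put $m=\phi_1^*\phi_2$. If they commute, then $m=0$. If $s_1s_2$ has order three, then $s_1\phi_2=\phi_2-\phi_1m$ and $s_2\phi_1=\phi_1-\phi_2m^*$ have the same image, so $\det m=1$. Thus, for such reflections satisfying the Coxeter relations of a simply laced tree, we can arrange that $(\phi_i^*\phi_j)$ is the Cartan matrix.

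\emph{Join} two reflections if their planes are not orthogonal. In a standard pair, the connected components of this graph generate the nontrivial factors. Call a standard group \emph{irreducible} if there is one component. By inspection:
\begin{itemize}
\item An irreducible standard group of rank greater than four is symmetric or a wreath product.
\item The irreducible parabolic subgroups of $K\wr S_n$ are symmetric groups and the groups $K\wr S_m$ on $m$ of the coordinate planes.
\item For $G$ irreducible and standard, the translates of any one plane span $[V,G]$. This space is nondegenerate unless $G=S_M$ with $p\mid M$, when its radical is $(1,\dots,1)\otimes k^2$.
\end{itemize}

\subsection{Proof of the proposition}
Assume the hypotheses of Proposition \ref{p:wild}. Put $U=V^G$, so that $[V,G]=U^\perp$ is degenerate and $p$ divides $|G|$. The following lemma is proved in the next two subsections.

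\begin{lemma}\label{l:comp}
The group $G$ is generated by reflections. Each connected component either generates an irreducible standard group, or consists of the transpositions of a subgroup $S_M$ whose Coxeter generators have $(\phi_i^*\phi_j)$ equal to the Cartan matrix.
\end{lemma}

Granting this, we obtain a standard pair $(V',G')$ with $V'^{G'}$ isotropic and with one factor for each component. We also obtain a surjection $[V',G']\to[V,G]$ that preserves the forms and matches the tensors $s-1$ of the reflections.

Its kernel lies in the radical. The radical is contained in $\bigoplus_g[V',g]$, where $g$ runs over $M/p$ disjoint $p$-cycles in each factor $S_M$ with $p\mid M$. The image of $[V',g]$ contains $[V,g]$, which has dimension at least $2(p-1)$. This is Corollary \ref{c:odd} for odd $p$, and for $p=2$ the element $g$ is a reflection. So $[V',g]$ maps isomorphically onto $[V,g]$, and the kernel is zero by Lemma \ref{l:indep}.

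Now $\dim V'=\dim V$, and Witt's theorem extends our isometry to $V'\to V$. It carries the reflections of $G'$ onto those of $G$, so $(V,G)$ is standard.\qed

\subsection{Proof of Lemma \ref{l:comp} when $\dim U^\perp/U\le2$}
Write $\bar V=U^\perp/U$, and let $T$ be the kernel of $G\to\Sp(\bar V)$. It is a $p$-group. We use a result of Yasuda \cite{Yas14}: if $\bZ/p$ acts without pseudoreflections, with Jordan blocks of sizes $d_i$, then a crepant resolution of the quotient can exist only if $\sum\binom{d_i}2=p$.

\emph{Suppose $p$ is odd.} For $g$ of order $p$, the form has rank $b(p-2)$ on $[V,g]$. Hence $p=3$, $b=2$ and $[V,g]+U=U^\perp$. It follows that $(g-1)U^\perp$ is the radical of $[V,g]$ and lies in $U$. So $g\in T$, and $g-1$ induces an injection $a_g:\bar V\to U$.

Thus $g\mapsto a_g$ embeds $T$ in $\operatorname{Hom}(\bar V,U)$. For nontrivial $g,h\in T$, both $a_g$ and $a_h$ have image $(g-1)(h-1)V$. If $h\notin\langle g\rangle$, an eigenvalue of $a_g^{-1}a_h$ cannot lie in $\bF_3$. An eigenvector then contradicts Lemma \ref{l:AS}, because $(g-1)^2(h-1)^2=0$. So $T=\langle g\rangle$.

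Conjugation changes $a_g$ by a sign, so $G/T\subseteq\{\pm1\}$. Yasuda's result excludes $G=T$. Hence $G=S_3$. Its involutions are reflections, and two of them have independent planes since $g$ has rank four. Now \S\ref{ss:refl} applies.

\emph{Suppose $p=2$.} By Lemma \ref{l:two}(b) and (d), a Sylow subgroup $S$ is elementary abelian, and $(g-1)(h-1)=0$ for all $g,h\in S$.

If $\bar V=0$, then $G=S$ and all planes are orthogonal, so only generation is in question. Let $g\neq1$ lie in no proper parabolic subgroup, so that $V^g=U$. If $G=\langle g\rangle$, then $g$ is a reflection by Lemma \ref{l:two}(a) and Yasuda's result. Otherwise take $h\ne1,g$ and apply Lemma \ref{l:two}(c) to $\langle g,h\rangle$. No summand with $H=\langle g\rangle$ occurs, so both other nontrivial types do. Then $h$ and $gh$ have smaller rank than $g$. They lie in proper parabolic subgroups, and so are products of reflections.

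If $\dim\bar V=2$, put $A=[V,S]$. It is isotropic, so $G_A$ is standard and is a product of copies of $S_2$. Thus $G_A=S$. By Lemma \ref{l:two}(a), involutions act trivially on $\bar V$. So $S=T$ and $G=S\rtimes K$, where $K\neq1$ has odd order and $R=[V,K]$ is a nondegenerate plane.

The sum of the $s-1$ over the reflections of $S$ is a nondegenerate $K$-invariant element of $\Lambda^2A$. Hence $K$ has determinant one on $A=(A\cap R)\oplus(A\cap R^\perp)$. But $A\cap R$ is at most a line, and $K$ acts nontrivially on any stable line in $R$. So $A\perp R$ and $G=S\times K$, as required.

\subsection{Proof of Lemma \ref{l:comp} when $\dim U^\perp/U\ge4$}
By Lemma \ref{l:generate}, $G$ is generated by reflections. If the planes of a connected set of reflections span $A\ne U^\perp$, then $G_A$ is irreducible and standard. This applies whenever $A$ is nondegenerate or $\dim A\le4$. It remains to treat a component $\cC$ that spans $U^\perp$.

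\emph{Step 1. If $p$ is odd, then $\dim U^\perp\ge7$.}
Suppose not. By Corollary \ref{c:odd}, $p=3$ and all elements of order three have rank four. Let $g$ be one that is central in a Sylow subgroup $S$. The standard group $P=G_{[V,g]}$ must be $S_3$. It is normalized by $S$, so $S=\langle g\rangle\times C_S(P)$. An element $h\in C_S(P)$ of order three has no Jordan block of size two, so it fixes the planes of $P$ pointwise. Then $[V,h]\perp[V,g]$, and Lemma \ref{l:indep} gives $\dim U^\perp\ge8$. Hence $S=\langle g\rangle$.

The transfer $v\mapsto\sum_{x\in S\backslash G}xv$ sends $[V,G]$ into $[V,S]$ and is invertible on $U$. So $U\subseteq[V,g]\cap V^g=\Tr_SV$. Consequently $U=\Tr_GV$, which has even dimension, and therefore $U=(g-1)^2V$. Then $g$ acts trivially on $\bar V$, so $\langle g\rangle=T$ is normal and $[V,g]$ is $G$-stable.

A reflection joined to one with plane in $[V,g]$ now also has its plane in $[V,g]$, by the last fact in \S\ref{ss:refl}. All planes are nondegenerate, so $\cC$ contains every reflection. Thus $U^\perp=[V,g]$, a contradiction.

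\emph{Step 2. Any two distinct joined reflections of $\cC$ generate a parabolic $S_3$.}
It suffices to show that no other irreducible standard group of rank four occurs.

If $p=2$, the alternative is $K\wr S_2$ with $K\ne1$ of odd order. Looking at pairs of reflections, we see that the planes of the reflections of odd order in $\cC$ are equal or orthogonal. Their sum $A$ is therefore nondegenerate. For the same reason, any plane not orthogonal to $A$ lies in $A$. Connectedness forces $A=0$.

If $p$ is odd, any three reflections lie in a proper parabolic subgroup by Step 1. So every irreducible parabolic subgroup of rank four lies in a larger irreducible standard one. This excludes (iii) and (iv). Suppose there is a parabolic $K\wr S_m$ with $K\ne1$ and $m\ge2$, and take $m$ maximal. Then $m\geq3$. Let $V_1,\dots,V_m$ be its coordinate planes.

Choose a plane $R$ neither contained in nor orthogonal to $\bigoplus V_i$, and let the projection $R\to V_i$ multiply $\omega$ by $c_i$. If $R$ is not orthogonal to $V_i+V_j$, then $G_{V_i+V_j+R}=K\wr S_3$, which gives $c_i+c_j=\frac12$. There are two cases.
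\begin{itemize}
\item If $R$ is orthogonal to some $V_l$, it is orthogonal to all but one, and $\sum c_i=\frac12\ne1$. Then $R+\bigoplus V_i$ is nondegenerate and gives a parabolic $K\wr S_{m+1}$, contrary to maximality.
\item Otherwise all $c_i=\frac14$. As $\frac34\neq1$, the space $V_1+V_2+V_3+R$ is nondegenerate and gives a parabolic $K\wr S_4$. But there, every plane is orthogonal to one of any three coordinate planes.
\end{itemize}

\emph{Step 3. A reflection $s\in\cC$ outside such an $S_3$ commutes with exactly one or with all of its transpositions.}
Normalize the transpositions so that $\phi_i^*\phi_j=-1$ for $i\neq j$ and $\phi_1+\phi_2+\phi_3=0$. Write $s=1-\phi\phi^*$. The matrices $m_i=\phi^*\phi_i$ sum to zero, and each is zero or has determinant one. So we must show that they are not all nonzero.

For odd $p$, the four reflections lie in a parabolic $S_4$, where this is clear. Let $p=2$ and suppose all $m_i\ne0$. Then $\psi=\phi+\phi_1m_2^*+\phi_2m_1^*$ is orthogonal to $\phi_1$ and $\phi_2$, and
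\[
\psi^*\psi=\det(m_1+m_2)-\det m_1-\det m_2=1.
\]
So the planes span a nondegenerate space of dimension six. Its parabolic subgroup must be $S_4$, whose planes span a degenerate space. This is a contradiction.

\emph{Step 4. Conclusion.}
Take $M\ge3$ maximal such that $\cC$ contains the transpositions of a subgroup $S_M$. If they do not exhaust $\cC$, some other $s\in\cC$ is joined to one of them. By Step 3, ``$i=j$ or $s$ commutes with $(ij)$'' is an equivalence relation with two classes. If one class were a singleton, $s$ and $S_M$ would generate $S_{M+1}$. So after relabeling, $(12),(23),(34),s$ form a diagram of type $D_4$ with center $(23)$.

For odd $p$, its Cartan matrix is invertible. The four planes span a nondegenerate space of dimension eight, whose parabolic subgroup must be $S_5$. But $S_5$ has no three commuting transpositions.

For $p=2$, number the four reflections in the order given. The highest root yields a reflection with $\phi=\phi_1+\phi_3+\phi_4$. Its plane and those of $\phi_1,\phi_3,\phi_4$ are orthogonal and dependent, contrary to Lemma \ref{l:indep}.

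So $\cC$ is the set of transpositions of $S_M$, and \S\ref{ss:refl} gives the Cartan matrix.\qed

\section{Proof of Proposition \ref{p:lift}}
\subsection{Lifting the representation}
In a standard pair, a Sylow $p$-subgroup $S$ permutes a basis of $V$, in which $\omega$ is the reduction of an $S$-invariant integral alternating form. (In type (ii), $S$ fixes a letter, say $n+1$, and one uses the roots $e_i-e_{n+1}$.) The same holds under the other hypothesis of the proposition, since $S$ fixes a nonzero vector and so lies in a standard parabolic subgroup.

Thus $V$ is a $p$-permutation module. Such a module lifts, uniquely up to isomorphism, to a $WG$-lattice $\bV$ with a basis permuted by $S$ \cite{Bro}. Averaging over $G/S$ lifts $\omega$ to a $G$-invariant symplectic form. All symmetric powers of $\bV^*$ are again $p$-permutation lattices. Hence, for every $H<G$,
\begin{equation}\label{e:inv}
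\bV^H/p=V^H,\qquad W[\bV]^H/p=k[V]^H.
\end{equation}
Put $\mathcal X=\bV/G$.

\subsection{Lifting the resolution}
Let $E$ and $I_j$ be as in Lemma \ref{l:extend}. Every exceptional divisor of $Y$ lies over a stratum whose stabilizer has rank two. This follows by induction from Lemma \ref{l:generate}, together with the case of $\Hilb^n\bA^2$ and of products, since all crepant resolutions have the same divisors.

Let $Q$ be a parabolic subgroup of rank two. The induced resolution of $V/Q$ is an affine space times either the minimal resolution of a tame $k^2/K$, or $\Hilb^2\bA^2$. Both lift to $W$, with their exceptional divisors; see \cite{Lie} for the former. In the latter, for $p=2$, the divisor lifts after doubling, so we replace $E$ by $2E$.

Let $\bI_j\subseteq W[\mathcal X]$ be the graded ideal of functions that vanish on the lift of $jE$ for every such $Q$. The ring $W[\mathcal X]/\bI_j$ is torsion-free, and $\bI_j/p\subseteq I_j$. The definition is compatible with the \'etale maps $\bV/P\to\mathcal X$ at points with stabilizer $P$.

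\begin{lemma}
For all sufficiently divisible $j$, we have $\bI_j/p=I_j$.
\end{lemma}
\begin{proof}
We use induction on $|G|$ and $\dim V$. For a product, $I_j$ is the tensor product of the ideals of the factors. For $S_n$ acting on $(k^2)^n$ there is at most one exceptional divisor, so $Y=\Hilb^n\bA^2$. In that case, and when $\dim V=2$, both $Y$ and $E$ lift, and the claim follows from Serre vanishing. So assume $V^G=0$ and $\dim V\ge4$. Then $F$ has codimension at least two.

Replace $E$ by a multiple. By induction, the claim holds as an equality of sheaves on $X\setminus0$ for all $j$. So $\Proj\bigoplus\bI_j/p^m$ gives compatible flat lifts to $W/p^m$ of $Y\setminus F$ and of $L=\cO(-E)$. The group $k^\times$ acts on them through Teichm\"uller representatives.

We show by induction on $m$ that their direct images define flat lifts of $(Y,L)$. Given this for $m$, choose a further lift to $W/p^{m+1}$ on each affine open set $\Omega\subseteq Y$; it is unique up to isomorphism. It differs from the given lift of $\Omega\setminus F$ by a class in
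\[
H^1(\Omega\setminus F,\mathcal A)=H^2_F(\Omega,\mathcal A),
\]
where $0\to\cO\to\mathcal A\to T_Y\to0$ is the Atiyah extension of $L$. These classes are canonical, and the local cohomology sheaves of degree less than two vanish. So they glue to an invariant element of $H^2_F(Y,\mathcal A)$. It is zero by Lemma \ref{l:weights}. Thus the given lift extends over each $\Omega$. The extension equals the direct image because $F$ has codimension at least two.

For large $j$ we have $H^1(Y,L^j)=0$. A homogeneous $f\in I_j$ therefore lifts compatibly to sections of $\bI_j/p^m$ on $X\setminus0$. By normality of $X$, these are elements of $W[\mathcal X]/p^m$. Their components of degree $\deg f$ converge to a lift $\tilde f\in W[\mathcal X]$. By Krull's intersection theorem, $\tilde f$ lies in $\bI_j$ at the generic points of the rank two strata of $X$. The conditions defining $\bI_j$ can be checked at those points, so $\tilde f\in\bI_j$.
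\end{proof}

Replace $E$ by a multiple again and put $\mathcal Y=\Proj\bigoplus\bI_j$. The algebra is finitely generated, by Nakayama's lemma in each degree. So $\mathcal Y$ is projective and birational over $\mathcal X$, and flat over $W$ with special fiber $Y$. Every nonempty closed $\Gm$-stable subset of $\mathcal Y$ meets $Y$, so $\mathcal Y$ is smooth over $W$. The divisor of the volume form is effective, since the generic fiber of $\mathcal X$ is canonical. It misses $Y$, so it is zero. The generic fiber of $\mathcal Y$ is thus a crepant resolution, and in characteristic zero this means it is symplectic.

\subsection{Identifying the pair}
By Proposition \ref{p:zero}, the geometric generic fiber of $(\bV,G)$ is standard, say with irreducible factors $G_i$. By \eqref{e:inv}, the spaces $[V,G_i]$ have the same dimensions as in characteristic zero. They are orthogonal and span $V$, so we may assume there is one factor.

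If $p$ is odd, no reflection has order $p$, by Corollary \ref{c:odd}. If $p=2$, no element acts on $\bV$ as $-1$, since $V$ is faithful. These facts give the conditions on $p$ in (i), (iii) and (iv).

In cases (iii) and (iv) we now have $p\nmid|G|$. So the character determines $V$, and $\omega$ is unique up to a scalar. In case (i) with $K\neq1$, the group $K^n$ splits $V$ into $n$ orthogonal planes, permuted in the usual way. In case (ii), the planes of the $n$ Coxeter generators span the $2n$-dimensional space $V$, so they are independent. By \S\ref{ss:refl}, their Gram matrix is the Cartan matrix. Its determinant $n+1$ must be nonzero, and $V$ is of type (ii).\qed

\section{Proof of Proposition \ref{p:zero}}\label{s:zero}
By spreading out we may take $k=\bC$. We refer to the facts (A1)--(A6) of the appendix. By (A1), it suffices to exclude the groups $P_i$, $O_i$ and $E(H)$. In each case, suppose $Y\to V/G$ is a symplectic resolution.

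\subsection{The groups $P_1,P_2,P_3$}
These have orders $320$, $1920$ and $3840$, and contain $G_0=Q_8\times_{\bZ/2}D_8$ as a normal subgroup. So $G/G_0$ embeds in $\operatorname{Out}(G_0)=S_5$, which permutes the five classes of reflections \cite{BS13}, and it contains a $5$-cycle.

An element $g\in G$ of order five permutes the basis $G_0/\{\pm1\}$ of $\operatorname{End}V$ up to sign, fixing only the identity. So $|\operatorname{tr}g|=1$, and $g$ is not a reflection. Hence a $5$-cycle fixes only the origin of $V/G_0$.

Exactly one symplectic resolution of $V/G_0$ contains a quintic del Pezzo surface in its central fiber \cite{DW}, so $G/G_0$ acts on it. Its Euler characteristic is $17$ by (A3), so the $5$-cycle fixes a point $y$. The fixed locus is symplectic and lies in the isotropic central fiber, so $y$ is isolated in it.

The stabilizer of $y$ embeds in $\Sp_4(\bC)$. It cannot be the Frobenius group of order $20$, $A_5$ or $S_5$. Indeed, a faithful symplectic representation of one of these contains two copies of an orthogonal irreducible of dimension at least three. So it is either $\bZ/5$ without reflections, or the dihedral reflection group of order ten. Neither is resolvable, by (A1). This contradicts (A2).

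\subsection{The groups $O_1,O_2,O_3$}
These contain $-1$, act irreducibly, and have $1$, $1$ and $2$ classes of reflections \cite{Coh,BRS}. Let $a_j$ be the dimension of the invariants of degree $2j$. Irreducibility gives $a_1=0$. The group $O_3$ contains $O_2=\SL_2(\bF_9)$. For the latter, Molien's formula, summed over the classes of $A_6$, gives
\[
360\,a_2=35+45\cdot3+40\cdot2-40\cdot4-90+144\cdot0=0.
\]

The torus $\Gm/\{\pm1\}$ acts on $Y$, and the tangent weights at a fixed point are $(a,1-a,b,1-b)$ with $a\ge b\ge1$. There is one fixed surface $C_0$, where $a=b=1$. It attracts a dense open set, so it is rational. There are also fixed curves, where $a>b=1$, and isolated points. By (A3) the curves are rational, and $b_2(C_0)$ plus the number of curves is $b_2(Y)\le2$.

We compute $\sum a_jq^j=\chi(Y,\cO)$ by localization.
\begin{itemize}
\item The surface contributes $\sum_j\chi(\Sym^jT_{C_0})q^j$, and $\chi(T_{C_0})=10-2b_2(C_0)>0$.
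\item An isolated point contributes $q^{a+b-2}$ plus higher terms.
\item A curve contributes terms of degree at least $a-1$. If $a=2$ and its normal line bundle of negative weight has degree $e$, these begin $-(e+1)q-\bigl((e+3)+(2e+1)\bigr)q^2$.
\end{itemize}
As $a_1=0$, there is a curve with $a=2$. Hence $G=O_3$, $C_0=\bP^2$, there is no other curve, and $e=7$. But then $a_2\ge27-10-15=2$, a contradiction.

\subsection{The groups $E(H)$}
Here $V=\h\oplus\h^*$ with $\dim\h=2$, and $G=\langle H,s\rangle$ contains $H<\GL(\h)$ with index two. The involution $s$ swaps $\h$ and $\h^*$ and commutes with $\SL(\h)$. The scalars in $H$ form a group $\mu_d$, which contains $\det H$. The group $\Gamma=H/\mu_d$ is $A_4$, $S_4$ or $A_5$. The subgroup $D=\langle\mu_d,s\rangle$ is dihedral and normal, with $G/D=\Gamma$ \cite[\S\S2--3]{BST22}. Put $N=|\Gamma|$.

\begin{lemma}
The subgroup $H_0<H$ generated by reflections has degrees $(N,N)$, and $H=\mu_dH_0$.
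\end{lemma}
\begin{proof}
Write $V=M\otimes\h$, where $M$ is the reflection representation of $D$. Let $A_j$ be the space of polynomials that transform under $D$ by the $j$th power of the sign and vanish to order $j$ on the fixed planes of its reflections. Then $Z=\Proj\bigoplus A_j$ is the ample model of minus the exceptional divisor on a minimal model of $V/D$ \cite{BCHM}. So it is projective and crepant over $V/D$, and $\Gamma$ acts on it.

Let $\ell=\langle e_1\rangle\subset\h$ have stabilizer $\Gamma_\ell\ne1$, and let $e_2$ span the other eigenline. Then $V=Me_1\oplus Me_2=T^*M$. Let $\delta\in A_1$ be the product of the root forms on $M$. The chart $\delta\ne0$ of $Z$ is $T^*(M/D)=\bC^4$. Indeed, near a mirror $x=0$ with momentum $y$, both consist of the functions regular in $x^2$ and $y/x$.

For $\beta\in\h^*$, the section $\delta\circ(1\otimes\beta)$ vanishes at the origin of this chart exactly when $\beta(e_1)=0$. So the stabilizer of the origin is $\Gamma_\ell$. By (A2), Lemma \ref{l:extend} and (A1), it acts on $\bC^4$ as a group generated by reflections.

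An element $h\in H$ with eigenvalues $\alpha,\alpha'$ on $e_1,e_2$ acts on $M/D$ with eigenvalues $\alpha/\alpha'$ and $\alpha^d$. The first character is faithful on $\Gamma_\ell$, so the second must be trivial. Thus $\alpha^{-1}h\in H$, and it fixes $\ell$ pointwise.

It follows that $H_0$ maps onto $\Gamma$ and has $\sum_\ell(|\Gamma_\ell|-1)=2N-2$ reflections. So its degrees satisfy $d_1+d_2=2N$. Its center has order $\gcd(d_1,d_2)$, so $\operatorname{lcm}(d_1,d_2)=N$. Hence $d_1=d_2=N$.
\end{proof}

Let $\mathsf C_1\subset\mathsf C$ be the space of parameters for $G$ supported on $H$, and let $c\in\mathsf C_1$ be very general. Then $X_c(G)=X_c(H)/\langle s\rangle$.

\begin{lemma}
Some singular point of $X_c(H)$ is not fixed by $s$.
\end{lemma}
\begin{proof}
Consider the baby Verma module $(\Sym\h)_{\mathrm{co}H_0}\otimes\h^*$ of $\mathsf H_c(H_0)$, with its graded simple head $L$ \cite{Gor}. Its Hilbert series is $2(1-q^N)^2/(1-q)^2$. Its two invariants have degrees congruent to $1$ modulo $N$ and at most $2N-2$, with only one in degree $1$. So their degrees are $1$ and $N+1$.

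If $\dim L=|H_0|$, then by (A4) every composition factor is a shift of $L$ and has one invariant. Then $1+q^N$ divides the Hilbert series, which is false. So $\dim L<|H_0|$. As $\mu_d$ acts through the grading, $L$ is also an $\mathsf H_c(H)$-module. By (A4), its central character $x$ is a singular point of $X_c(H)$.

Take bases $x_i$ of $\h$ and $y_i$ of $\h^*$ with $\omega(y_i,x_j)=\delta_{ij}$, and put $\epsilon_r=\det_\h r$. The Euler element
\[
\mathsf{eu}=\sum_ix_iy_i+\sum_r\frac{c(r)}{1-\epsilon_r}\,r
\]
is central in $\mathsf H_c(H)$. The sum $s(\mathsf{eu})+\mathsf{eu}$ is a central linear combination of reflections, hence zero. On the other hand,
\[
\mathsf{eu}(x)=\sum_rc(r)\frac{1+\epsilon_r^{-1}}{2(1-\epsilon_r)}.
\]
Conjugation by $s$ inverts $\epsilon_r$. So on the characteristic function of a $G$-class of reflections of order three, this linear form equals a quarter of the size of the class. Thus $\mathsf{eu}(x)\ne0$ for our $c$, and $sx\ne x$.
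\end{proof}

The image $\bar x\in X_c(G)$ of this point is singular and lies outside the branch locus. Let $Y_c\to X_c(G)$ be the resolution from (A5). The class $c$ of its symplectic form vanishes on every complete curve. Since $c$ is very general, the class of every such curve lies in the annihilator $\mathsf C_1^\perp$. The dimension of $\mathsf C_1^\perp$ is the number of classes of reflections outside $H$.

Such a reflection fixes no nonzero vector of $\h$, so it generates a parabolic subgroup of order two. By (A6), each class gives a leaf of $A_1$ singularities in $X_c(G)$. These leaves lie in the branch locus, because the leaves of $X_c(H)$ are labeled by subgroups of $H$.

Let $D_j\subset Y_c$ be the exceptional divisors over these leaves, with general fibers $\ell_j$. Since $D_i\cdot\ell_j=-2\delta_{ij}$, the $\ell_j$ form a basis of $\mathsf C_1^\perp$. A curve over $\bar x$ has nonzero class, so it meets some $D_j$. This puts $\bar x$ in the branch locus, a contradiction.\qed

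\appendix
\section{Summary of the results used over $\bC$}
Let $\mathsf C$ be the space of class functions on the reflections of $G$. For $c\in\mathsf C$, let $\mathsf H_c(G)$ be the quotient of $TV\rtimes G$ by the relations $[v,w]=\sum_rc(r)\omega_r(v,w)r$. Here $\omega_r$ is the pullback of $\omega$ under the projection to $[V,r]$. Let $X_c(G)$ be the spectrum of its center.

\begin{enumerate}
\item[(A1)] A resolvable group is generated by reflections \cite{Ver}. It is then a product of symplectically irreducible groups, each parabolic and so resolvable. A resolvable irreducible group not of type (i)--(iv) must be one of Cohen's groups $E(H)$, $O_1$, $O_2$, $O_3$, $P_1$, $P_2$, $P_3$ in $\Sp_4(\bC)$ \cite{Coh}. This combines \cite{Gor,Bel09,BS16,Yam,BST22,BST23}. The corrections to Cohen's list are accounted for in \cite[Remark 4.1]{Thi}.

\item[(A2)] Let $(V,G)$ be resolvable and let $Z\to V/G$ be projective, birational and crepant, with $Z$ normal. Then every affine open subset of $Z$ has a symplectic resolution. If $Z=Y'/(G/N)$ for an equivariant symplectic resolution $Y'$ of $V/N$, then the stabilizer of any $y\in Y'$ acts resolvably on $T_yY'$ \cite[\S2]{BS16}.

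\item[(A3)] A symplectic resolution $Y$ has no odd rational cohomology, and $b_{2j}(Y)$ is the number of conjugacy classes of elements of rank $2j$ \cite{Kal02}.

\item[(A4)] Simple $\mathsf H_c(G)$-modules have dimension at most $|G|$. Equality holds exactly over the smooth points of $X_c(G)$. Over such a point the simple module is unique, and is the regular representation of $G$. See \cite[Theorem 1.7]{EG} and \cite[\S1.2]{BS13}.

\item[(A5)] If $Y$ is a symplectic resolution, there is a linear isomorphism $\mathsf C\cong H^2(Y,\bC)$ and a topologically trivial family of projective symplectic resolutions $Y_c\to X_c(G)$ with $Y_0=Y$. The symplectic form of $Y_c$ has class $c$. See \cite{Nam} and \cite[Theorem 1.4]{Bel16}.

\item[(A6)] Each symplectic leaf of $X_c(G)$ is labeled by a conjugacy class of parabolic subgroups, through the associated graded of its ideal. If a reflection $r$ generates a parabolic subgroup of order two and $c(r)=0$, then there is a leaf with this label, and its transversal singularity is $A_1$. See \cite{Los} and \cite[Appendix A]{BS13}.
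\end{enumerate}

\end{document}
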